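\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}[section]

\begin{document}

\title{A Borel--Tits theorem for groups of birational transformations}
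\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study abstract homomorphisms from perfect connected Lie groups, and from Chevalley groups over uncountable fields, to the group of birational transformations of a variety of any dimension in characteristic zero. We show that if there are no invariant rational functions, then the variety is birational to a homogeneous space and the action factors through a linear algebraic group. This leads to a Borel--Tits theorem for Cremona groups. In particular, every birational action of $\SL_{n+1}(\C)$ in dimension less than $2n$ is algebraic up to a field embedding, and this bound is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic $0$, and let $\Bir(X)$ be its group of birational transformations. A \emph{birational action} of a group $G$ on $X$ is a homomorphism of abstract groups $\rho\colon G\to\Bir(X)$. Even if $G$ is a Lie group or an algebraic group, no continuity is required. A basic problem is to decide how far such an action can be from the action of an algebraic group.

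For linear representations this problem goes back to Armand Borel and Jacques Tits \cite{BT}. They conjectured, roughly, that all abstract representations of a simple algebraic group over a field $F$ come from ring homomorphisms from $F$ to finite dimensional commutative algebras. This was proved by Tits over the real numbers \cite{Tits}, and by Igor Rapinchuk for split groups of rank at least $2$ in characteristic $0$ \cite{Rap}.

Much less is known for birational actions, since there is no a priori bound on the degrees of the transformations $\rho(g)$. After the work of Julie D\'eserti on the automorphisms of the plane Cremona group \cite{Des}, Serge Cantat showed that a faithful birational action of $\PGL_{n+1}(\C)$ on a complex variety requires $\dim(X)\geq n$, and he classified the actions in dimension $n$ \cite{Can}. Christian Urech studied actions of Cremona groups in dimension $n+1$, under the assumption that $\PGL_{n+1}(\C)$ acts algebraically \cite{Ure}. As far as we know, the abstract actions of $\PGL_{n+1}(\C)$ have not been described in arbitrary dimension.

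In this article we solve the problem in all dimensions, for groups over uncountable fields. Groups over countable fields are not covered by our method (see Question~\ref{ques:countable}). By a \emph{Chevalley group} we mean a split, simply connected and almost simple algebraic group. Our main result is the following:

\begin{theorem}\label{thm:main}
Let $G$ be either a connected real Lie group with perfect Lie algebra, or the group $\G(F)$ of points of a Chevalley group over an uncountable field $F$. Let $\rho\colon G\to \Bir(X)$ be a birational action such that $k(X)^G=k$. Then $X$ is birational to a homogeneous space of a connected linear algebraic group $H$ over $k$, in such a way that $\rho$ is given by a homomorphism $G\to H$ with Zariski dense image.
\end{theorem}

The theorem applies in particular to compact groups such as $\operatorname{SO}(3)$ and to groups of rank one. The assumption on invariant functions cannot be dropped (see Example~\ref{ex:unbounded}). However, it always holds on the geometric generic fibre of the fibration that these functions define. Theorem~\ref{thm:main} therefore describes all actions fibrewise, and we obtain:

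\begin{corollary}\label{cor:linear}
Let $G$ be as in Theorem~\ref{thm:main} and let $\rho\colon G\to\Bir(X)$ be any non-trivial birational action. Then $X$ is uniruled and $\rho(G)$ is linear over a field of characteristic $0$.
\end{corollary}

\subsection{Actions of Chevalley groups}
If $B$ is a finite dimensional commutative $k$-algebra, then $\G(B)$ is an algebraic group over $k$. Every ring homomorphism $F\to B$ thus yields an action of $\G(F)$ on the homogeneous spaces of $\G(B)$. In rank at least $2$ there are no further examples:

\begin{theorem}\label{thm:BT}
Let $\G$ be a Chevalley group of rank at least $2$ and let $F$ be an uncountable field of characteristic $0$. Assume that $\G(F)$ acts birationally on $X$ without non-constant invariant rational functions. Then there exist a finite dimensional commutative $k$-algebra $B$, a ring homomorphism $F\to B$, a closed subgroup $P\subset \G(B)$, and a $\G(F)$-equivariant birational map $X\dashrightarrow \G(B)/P$.
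\end{theorem}

\subsection{Actions in small dimension}
We also determine, for special linear groups, the first dimension in which algebras other than $k$ are needed.

\begin{theorem}\label{thm:small}
Let $F=\R$ or $F=\C$, let $n\geq 2$, and assume that $\dim(X)<2n$. Then every non-trivial birational action of $\SL_{n+1}(F)$ on $X$ is obtained from a rational action of the algebraic group $\SL_{n+1,k}$ by means of a field embedding $F\to k$.
\end{theorem}

For $F=k=\C$ and $\dim(X)\leq n$, the corresponding statement for $\PGL_{n+1}$ is part of the theorem of Cantat. The case $\dim(X)=n+1$ shows that the algebraicity assumed in \cite{Ure} always holds up to a field embedding. The conclusion fails in dimension $2n$ (see Example~\ref{ex:sharp}).

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation for families of birational transformations and recalls the characteristic variety of a space of vector fields. In Section~\ref{sec:tangent} we attach such a space to every subgroup of $\Bir(X)$, and we prove a boundedness criterion for groups that are essentially products of finitely many abelian subgroups. The theorems above are deduced from this criterion in Section~\ref{sec:proofs}. The last section contains examples and questions.

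\section{Preliminaries}\label{sec:prelim}

Varieties are irreducible, points are $k$-points, and finite sets count as countable. We write $K=k(X)$ and denote by $\Theta=\Der_k(K)$ the space of rational vector fields on $X$. An element $g\in\Bir(X)$ acts on $\Theta$ by the push-forward $g_*$.

\subsection{Families of birational transformations}
A \emph{family} $\Phi$ parametrized by a smooth variety $T$ is an isomorphism over $T$ between two open subsets of $T\times X$ that both surject onto $T$. Its \emph{members} are the transformations $\Phi_t\in\Bir(X)$ for $t\in T$. A family is \emph{pointed} if a point $t_0$ with $\Phi_{t_0}=\id$ has been chosen. Families can be inverted, pulled back, and multiplied by elements of $\Bir(X)$. The product $\Phi\Psi$ of two families has the members $\Phi_s\Psi_t$ and is parametrized by the product of the parameter spaces. If two families over $T$ have the same members over a dense subset, then they have the same members over all of $T$.

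The following fact is well known (compare \cite{BF}).

\begin{lemma}\label{lem:countable}
The group $\Bir(X)$ is covered by countably many families.
\end{lemma}

\begin{proof}
We may assume that $X$ is projective. The Hilbert scheme of $X\times X$ is a countable union of projective schemes. In each of them, the graphs of birational transformations form a constructible set. Let $T$ be a locally closed subvariety contained in this set. Its generic point corresponds to a birational transformation over $k(T)$, which spreads out to a family over a dense open subset of $T$. We conclude by induction on $\dim(T)$.
\end{proof}

The members of a family have bounded degree. Hence, the regularization theorem of Andr\'e Weil takes the following form.

\begin{theorem}[\cite{Weil}, see also \cite{HZ} and {\cite[Section 2]{Can}}]\label{thm:weil}
Let $G\subset\Bir(X)$ be a subgroup all of whose elements are members of one family. Then there exist a variety $Y$, an algebraic group $H$ acting faithfully and regularly on $Y$, and a birational map $X\dashrightarrow Y$ that conjugates $G$ to a subgroup of $H$.
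\end{theorem}

A tangent vector $v$ to $T$ at $t$ defines a rational vector field $(\partial_v\Phi_t)\circ\Phi_t^{-1}$ on $X$. These vector fields form a finite dimensional $k$-subspace $V(\Phi,t)\subset\Theta$. For $g,g'\in\Bir(X)$, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{aligned}
V(g\Phi g',t)&=g_*V(\Phi,t),\\
V(\Phi\Psi,(s,t))&=V(\Phi,s)+(\Phi_s)_*V(\Psi,t).
\end{aligned}
\end{equation}
Moreover, $V(\Phi,t)$ does not change if we pull back $\Phi$ by a morphism whose differential is surjective at the chosen point above $t$.

\subsection{Spaces of vector fields}
The notions in this subsection are classical in the theory of linear differential equations (see for instance \cite{Spe}).

Let $\mathcal{P}$ be the space of linear differential operators $\Theta\to K$, and let $\mathcal{P}_r$ be the subspace of operators of order at most $r$. The associated graded space is a free module of finite rank over the polynomial ring $S=\operatorname{Sym}_K(\Theta)$, where the multiplication by $\xi\in\Theta$ is induced by $P\mapsto\xi\circ P$.

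For a $k$-subspace $V\subset\Theta$, let $M(V)$ be the quotient of $\mathcal{P}$ by the operators that vanish on $V$, with the induced filtration. Then $\gr M(V)$ is a finitely generated graded $S$-module. Its support $\Ch(V)\subset\operatorname{Spec}(S)$ is the \emph{characteristic variety} of $V$. We denote by $h_V(r)$ the dimension over $K$ of the image of $\mathcal{P}_r$ in $M(V)$. In other words, $h_V(r)$ is the rank of the matrix $(P(\xi))_{P\in\mathcal{P}_r,\,\xi\in V}$. If $V\neq 0$, then for large $r$ the function $h_V$ is a polynomial of degree $\dim\Ch(V)$, by Hilbert's theorem.

\begin{lemma}\label{lem:char}
Let $V,W\subset\Theta$ be $k$-subspaces.
\begin{enumerate}
\item If $V\subset W$, then $h_V\leq h_W$ and $\Ch(V)\subset\Ch(W)$.
\item We have $h_{V+W}\leq h_V+h_W$.
\item For $g\in\Bir(X)$ we have $h_{g_*V}=h_V$ and $\Ch(g_*V)=g(\Ch(V))$.
\item We have $\dim_k(V)=\sup_r h_V(r)$.
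\item If $\xi\in\Theta$ satisfies $[\xi,V]=0$, then the linear form $\xi\in S$ vanishes on $\Ch(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three claims follow from the definitions, as does the inequality $h_V(r)\leq\dim_k(V)$.

For (4), let $\xi_1,\dots,\xi_m\in V$ be linearly independent over $k$, and assume that $h_V(r)<m$ for all $r$. Then there are $c_1,\dots,c_m\in K$, not all zero, such that $\sum_j c_jP(\xi_j)=0$ for all $P\in\mathcal{P}$. Choose such a relation with as few terms as possible and with one coefficient equal to $1$. Apply $\partial\in\Theta$ to it and subtract the relation for $\partial\circ P$. This gives the shorter relation $\sum_j\partial(c_j)P(\xi_j)=0$, so $\partial(c_j)=0$ for all $j$ and $\partial$. Hence the $c_j$ belong to $k$, which is a contradiction.

For (5), let $P\in\mathcal{P}_r$. The operator $\eta\mapsto P([\xi,\eta])$ vanishes on $V$, and it differs from $\xi\circ P$ by an operator of order at most $r$. Therefore $\xi$ annihilates $\gr M(V)$.
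\end{proof}

Since the rank of a matrix is lower semicontinuous, we also have:

\begin{lemma}\label{lem:semicont}
Let $\Phi$ be a family over $T$, let $W\subset\Theta$ be a finite dimensional $k$-subspace, and let $r\geq0$. The functions $t\mapsto h_{V(\Phi,t)}(r)$ and $t\mapsto h_{W+(\Phi_t)_*W}(r)$ are lower semicontinuous on $T$.
\end{lemma}

\begin{proof}
Locally on $T$, each of them is the rank of the restriction to $\{t\}\times X$ of a matrix of rational functions on $T\times X$. The entries are regular at the generic point of every fibre.
\end{proof}

\section{The tangent space of an abstract subgroup}\label{sec:tangent}

\subsection{Construction}
An uncountable group of transformations contains dense subsets of algebraic families. This observation has been used, for instance, by Serge Cantat, Andriy Regeta and Junyi Xie for automorphisms of affine varieties \cite{CRX}. We need a version of it that is stable under countable partitions.

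A set of points of a variety $T$ is \emph{thick} if it is not contained in a countable union of proper closed subsets. A thick set is dense, and its intersection with a dense open set is thick. If a countable union of sets is thick, then one of them is thick. Given a subgroup $A\subset\Bir(X)$, we call a family $\Phi$ over $T$ \emph{$A$-thick} if the set $\{t\in T\mid\Phi_t\in A\}$ is thick.

Inverses of $A$-thick families, and their translates by elements of $A$, are $A$-thick. The same is true for products. Indeed, let $\Sigma\subset T$ and $\Sigma'\subset T'$ be thick, and let $Z_1,Z_2,\dots$ be proper closed subsets of $T\times T'$. We first choose $t\in\Sigma$ such that no $Z_j$ contains $\{t\}\times T'$, and then $t'\in\Sigma'$ such that no $Z_j$ contains $(t,t')$.

\begin{definition}
We denote by $A^0$ the set of elements of $A$ that are members of a pointed $A$-thick family. The \emph{tangent space} $L(A)\subset\Theta$ is the union of the spaces $V(\Phi,t_0)$ over all pointed $A$-thick families $(\Phi,t_0)$.
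\end{definition}

By the above, $A^0$ is a subgroup. By \eqref{eq:chain}, the union defining $L(A)$ is directed, so $L(A)$ is a $k$-vector space, and it is invariant under $A$. If $A\subset A'$, then $L(A)\subset L(A')$. If $\Phi$ is any $A$-thick family and $\Phi_t\in A$, then the family $\Phi\Phi_t^{-1}$ is $A$-thick and pointed at $t$. Therefore,
\begin{equation}\label{eq:incl}
V(\Phi,t)\subset L(A)\qquad\text{whenever }\Phi_t\in A.
\end{equation}

\begin{lemma}\label{lem:cover}
Every subgroup $A\subset\Bir(X)$ is covered by countably many $A$-thick families. The subgroup $A^0$ has countable index in $A$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a family over $T$ and let $\Sigma=\{t\mid\Phi_t\in A\}$. If $\Sigma$ is not thick, then it is covered by countably many smooth locally closed subvarieties of smaller dimension, to which we restrict $\Phi$. The first claim thus follows from Lemma~\ref{lem:countable} by induction on the dimension. If $\Phi$ is $A$-thick and $\Phi_s,\Phi_t\in A$, then $\Phi_s\Phi_t^{-1}\in A^0$. This gives the second claim.
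\end{proof}

\begin{lemma}\label{lem:abelian}
If $A$ is abelian, then all elements of $L(A)$ vanish on $\Ch(L(A))$.
\end{lemma}

\begin{proof}
Let $\Phi$ and $\Psi$ be pointed $A$-thick families. The equality $\Phi_s\Psi_t=\Psi_t\Phi_s$ holds for a dense set of pairs $(s,t)$, and hence for all of them. Differentiating at the marked points, we see that any two elements of $L(A)$ commute. Now apply Lemma~\ref{lem:char}(5).
\end{proof}

\subsection{Products of abelian subgroups}

\begin{definition}\label{def:adm}
A group $G$ is \emph{admissible} if it has abelian subgroups $A_1,\dots,A_N$, with $N\geq1$, such that:
\begin{enumerate}
\item countably many left translates of the set $A_1A_2\cdots A_N$ cover $G$;
\item for each $i$, every subgroup of countable index in $A_i$ generates $G$ as a normal subgroup.
\end{enumerate}
\end{definition}

Quotients of admissible groups are admissible. An admissible group has no proper subgroup of finite index, since a normal subgroup of finite index meets $A_1$ in a subgroup of finite index.

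For the rest of this section, we fix an admissible subgroup $G\subset\Bir(X)$ with $K^G=k$, together with subgroups $A_1,\dots,A_N$ as in Definition~\ref{def:adm}. The next two lemmas translate the two conditions into properties of tangent spaces.

\begin{lemma}\label{lem:sum}
For all $r$ we have $h_{L(G)}(r)\leq\sum_{i=1}^N h_{L(A_i)}(r)$.
\end{lemma}

\begin{proof}
Fix $r$. Since $L(G)$ is a directed union, there is a pointed $G$-thick family $(\Phi,t_0)$ over a variety $T$ such that $h_{V(\Phi,t_0)}(r)=h_{L(G)}(r)$. By Lemma~\ref{lem:semicont}, after shrinking $T$ we have $h_{V(\Phi,t)}(r)\geq h_{L(G)}(r)$ for all $t\in T$.

Cover each $A_i$ by countably many $A_i$-thick families. Whenever $\Phi_t\in G$, we can write
\begin{equation}\label{eq:factor}
\Phi_t=g\,\Psi^1_{s_1}\cdots\Psi^N_{s_N},\qquad \Psi^i_{s_i}\in A_i,
\end{equation}
where $g$ lies in a fixed countable set and $\Psi^i$ is one of the families covering $A_i$. As $\Phi$ is $G$-thick, one single choice of $g,\Psi^1,\dots,\Psi^N$ works for a dense set of $t$. We fix this choice.

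Let $\Sigma$ be the set of tuples $(t,s_1,\dots,s_N)$ that satisfy \eqref{eq:factor}. Some irreducible component of the closure of $\Sigma$ dominates $T$. By generic smoothness, this component has a dense open subset $Y$ that is smooth over $T$. The set $\Sigma\cap Y$ is dense in $Y$, so the pull-backs to $Y$ of the families $\Phi$ and $g\Psi^1\cdots\Psi^N$ coincide. Choose $(t,s_1,\dots,s_N)\in\Sigma\cap Y$ and put $g_i=g\Psi^1_{s_1}\cdots\Psi^{i-1}_{s_{i-1}}$. From \eqref{eq:chain} and \eqref{eq:incl} we obtain
\[
V(\Phi,t)\subset\sum_{i=1}^N(g_i)_*V(\Psi^i,s_i)\subset\sum_{i=1}^N(g_i)_*L(A_i).
\]
The claim follows from parts (1), (2) and (3) of Lemma~\ref{lem:char}.
\end{proof}

\begin{lemma}\label{lem:span}
We have $G^0=G$. Moreover, for each $i$ the subspace $\sum_{g\in G}g_*L(A_i)$ of $L(G)$ spans $\Theta$ over $K$.
\end{lemma}

\begin{proof}
Denote this subspace by $W$. Let $\mathcal{S}$ be the set of finite products of families of the form $g\Psi g^{-1}$, where $g\in G$ and $\Psi$ is pointed and $A_i$-thick. The families in $\mathcal{S}$ are pointed and $G$-thick. By Lemma~\ref{lem:cover}, the conjugates of $A_i^0$ generate $G$. So every element of $G$ is a member of a family in $\mathcal{S}$, and $G^0=G$. By \eqref{eq:chain} and \eqref{eq:incl}, every $\Phi\in\mathcal{S}$ satisfies $V(\Phi,t)\subset W$ for a dense set of parameters $t$.

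We may assume that $X$ is projective. For a family $\Phi$, let $R_\Phi\subset X\times X$ be the closure of the image of the map $(t,x)\mapsto(x,\Phi_t(x))$. It is irreducible. Choose $\Phi\in\mathcal{S}$ such that $R=R_\Phi$ has maximal dimension. For $\Psi\in\mathcal{S}$ we have $R\subset R_{\Phi\Psi}$, because $\Psi$ is pointed, and so $R=R_{\Phi\Psi}$. If $g\in G$ is a member of $\Psi$, it follows that $R_{\Phi g}\subset R$. But $R_{\Phi g}$ is the strict transform of $R$ under $g^{-1}\times\id$. Hence $R$ is invariant under the action of $G$ on the first factor.

The fibres of the first projection $R\to X$ therefore define a $G$-invariant rational map from $X$ to the Hilbert scheme of $X$. This map is constant, since $K^G=k$. Thus $R=X\times Z$ for some $Z$, and $Z=X$ because $R$ contains the diagonal. By generic smoothness, the map $t\mapsto\Phi_t(x)$ has surjective differential for all $(t,x)$ in a dense open set. We can choose such a pair with $V(\Phi,t)\subset W$. Then some vector fields in $W$ are regular at $\Phi_t(x)$ and span the tangent space at this point, which we may take to be smooth.
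\end{proof}

\begin{proposition}\label{prop:finite}
The space $L(G)$ has finite dimension over $k$.
\end{proposition}

\begin{proof}
Assume the contrary. By Lemma~\ref{lem:char}(4) the function $h_{L(G)}$ is unbounded, so the dimension $c$ of $\Ch(L(G))$ is positive. By Lemma~\ref{lem:sum}, there is an index $i$ such that $\dim\Ch(L(A_i))\geq c$. As $\Ch(L(A_i))$ is a closed subset of $\Ch(L(G))$, it contains a $c$-dimensional irreducible component $C$ of $\Ch(L(G))$.

The group $G$ permutes the finitely many irreducible components of $\Ch(L(G))$. Since it has no proper subgroup of finite index, it preserves $C$. The ideal of $C$ in $S$ contains $L(A_i)$ by Lemma~\ref{lem:abelian}, so it contains $g_*L(A_i)$ for all $g\in G$. By Lemma~\ref{lem:span} it contains all linear forms. Hence $C$ is the origin, which contradicts $c>0$.
\end{proof}

\subsection{Boundedness}
It remains to pass from the tangent space back to the group.

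\begin{theorem}\label{thm:bounded}
Let $G\subset\Bir(X)$ be an admissible subgroup with $k(X)^G=k$. Then all elements of $G$ are members of one family.
\end{theorem}

\begin{proof}
Write $L=L(G)$. By Proposition~\ref{prop:finite}, Lemma~\ref{lem:span} and Lemma~\ref{lem:char}(4), we can replace $X$ by a smooth dense open subset and find an integer $r$ with the following properties. The vector fields in $L$ are regular, they span the tangent space at every point, and each of them is determined by its $r$-jet at any given point.

Let $f\in\Bir(X)$ satisfy $f_*L=L$, and assume that $f$ has the same $(r+1)$-jet as the identity at some point $x$. We claim that $f=\id$. For $\xi\in L$, the fields $f_*\xi$ and $\xi$ have the same $r$-jet at $x$, so they are equal. Hence, for $a\in\mathcal{O}_{X,x}$ and $\xi_1,\dots,\xi_m\in L$, the functions $\xi_1\cdots\xi_m(a\circ f)$ and $\xi_1\cdots\xi_m(a)$ take the same value at $x$. Since $L$ spans the tangent space at $x$, the functions $a\circ f$ and $a$ have the same Taylor series. This proves the claim.

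Next, all members of a $G$-thick family $\Phi$ preserve $L$. Indeed, the set of $t$ with $\dim_k(L+(\Phi_t)_*L)>\dim_k(L)$ is open, by Lemmas~\ref{lem:char}(4) and~\ref{lem:semicont}. It misses the dense set where $\Phi_t\in G$, so it is empty.

Let $J$ be the variety of invertible $(r+1)$-jets of maps from $X$ to $X$. For a family $\Phi$, sending $(t,x)$ to the jet of $\Phi_t$ at $x$ defines a morphism from the domain of $\Phi$ to $J$. Let $Z_\Phi$ be the closure of its image, which is irreducible. Choose a pointed $G$-thick family $\Phi$ such that $Z_\Phi$ has maximal dimension.

Let $g\in G$. Since $G=G^0$, it is a member of a pointed $G$-thick family $\Psi$. Both $Z_\Phi$ and $Z_{g\Phi}$ are contained in $Z_{\Psi\Phi}$, which equals $Z_\Phi$ by maximality. Composition with $g$ induces a birational map $Z_\Phi\dashrightarrow Z_{g\Phi}$, so $Z_{g\Phi}=Z_\Phi$. The images of the two jet morphisms are dense constructible subsets of this variety, and hence they meet. So there are $s$, $t$ and $x$ such that $g\Phi_t$ and $\Phi_s$ have the same $(r+1)$-jet at $x$. The claim, applied to $\Phi_s^{-1}g\Phi_t$, gives $g=\Phi_s\Phi_t^{-1}$. Thus every element of $G$ is a member of the family $\Phi\Phi^{-1}$.
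\end{proof}

\section{Lie groups and Chevalley groups}\label{sec:proofs}

\subsection{Admissibility}

\begin{lemma}\label{lem:chev}
If $\G$ is a Chevalley group and $F$ an uncountable field, then $\G(F)$ is perfect and admissible.
\end{lemma}

\begin{proof}
We use the standard structure theory from \cite{Ste}. By the Bruhat decomposition, $\G(F)$ is a finite product of root subgroups, each isomorphic to $(F,+)$. Moreover, $\G(F)$ is perfect and its proper normal subgroups are contained in its finite centre. A subgroup of countable index in a root subgroup is infinite, so it generates $\G(F)$ as a normal subgroup.
\end{proof}

\begin{lemma}\label{lem:lie}
A connected real Lie group $G$ with perfect Lie algebra $\mathfrak{g}$ is perfect and admissible.
\end{lemma}

\begin{proof}
We may assume that $\mathfrak{g}\neq0$. Write $\mathfrak{g}/\operatorname{rad}(\mathfrak{g})$ as a sum of simple Lie algebras $\mathfrak{s}_1,\dots,\mathfrak{s}_m$. An ideal of $\mathfrak{g}$ with non-zero image in every $\mathfrak{s}_j$ equals $\mathfrak{g}$, because the quotient by it is both solvable and perfect.

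Choose $x\in\mathfrak{g}$ with non-zero image in every $\mathfrak{s}_j$. Its adjoint orbit spans an ideal, so it contains a basis $x_1,\dots,x_N$ of $\mathfrak{g}$. Put $A_i=\exp(\R x_i)$. The set $A_1\cdots A_N$ is a neighbourhood of the identity, and so countably many of its translates cover $G$.

Let $A'\subset A_i$ be a subgroup of countable index. There are uncountably many $t\in\R$ with $\exp(tx_i)\in A'$. For each $j$, the numbers $t$ such that $\exp(tx_i)$ acts trivially on $\mathfrak{s}_j$ form a discrete subgroup of $\R$. Hence some $a\in A'$ acts non-trivially on every $\mathfrak{s}_j$. The subspaces $\Ad(g)(\Ad(a)-\id)\mathfrak{g}$, for $g\in G$, then span $\mathfrak{g}$. Consequently, for suitable $g_1,\dots,g_l\in G$, the map
\[
G^l\to G,\qquad (b_1,\dots,b_l)\mapsto \prod_{j=1}^l g_j\,(ab_ja^{-1}b_j^{-1})\,g_j^{-1}
\]
is a submersion at the identity. So the normal subgroup generated by $a$ and the commutator subgroup are both open, and therefore equal to $G$.
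\end{proof}

\subsection{The structure of the actions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:chev} and~\ref{lem:lie}, the group $\rho(G)$ is perfect and admissible. By Theorems~\ref{thm:bounded} and~\ref{thm:weil}, we may assume that it is a dense subgroup of an algebraic group $H$ acting faithfully and regularly on $X$. The group $H$ is connected, since $\rho(G)$ has no proper subgroup of finite index. As $\rho(G)$ is perfect, $H$ has no non-trivial abelian variety as a quotient, so $H$ is linear by Chevalley's structure theorem. Finally, $k(X)^H=k$, so $H$ has an open orbit by Rosenlicht's theorem \cite{Ros}.
\end{proof}

Let us now consider an arbitrary birational action of one of these groups $G$, and put $K_0=K^G$. An element of $K$ that is algebraic over $K_0$ has a finite orbit, so it is fixed by $G$. Thus $K_0$ is algebraically closed in $K$. Let $\bar K_0$ be an algebraic closure of $K_0$. Then $K\otimes_{K_0}\bar K_0$ is the function field of a variety $\bar X$ over $\bar K_0$, which we call the \emph{geometric generic fibre}. The group $\rho(G)$ acts faithfully and birationally on $\bar X$, and its field of invariants is $K^G\otimes_{K_0}\bar K_0=\bar K_0$.

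\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Theorem~\ref{thm:main}, applied to $\bar X$, embeds $\rho(G)$ in a linear algebraic group over $\bar K_0$ and shows that $\bar X$ is unirational. Since $\rho$ is non-trivial, $\bar X$ has positive dimension. Hence $X$ is uniruled.
\end{proof}

We use the following special case of the theorem of Igor Rapinchuk.

\begin{theorem}[\cite{Rap}]\label{thm:rap}
Let $\G$ be a Chevalley group of rank at least $2$, let $F$ be a field of characteristic $0$, and let $\varphi\colon\G(F)\to H$ be an abstract homomorphism with dense image to a linear algebraic group over $k$. Then there exist a finite dimensional commutative $k$-algebra $B$, a ring homomorphism $F\to B$, and a morphism of algebraic groups $\G(B)\to H$ such that $\varphi$ coincides with the composition $\G(F)\to\G(B)\to H$ on a subgroup of finite index.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:BT}]
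Apply Theorem~\ref{thm:rap} to the homomorphism given by Theorem~\ref{thm:main}. The subgroup of finite index is all of $\G(F)$. The image of $\G(B)\to H$ is closed and dense, so $\G(B)$ acts transitively on every homogeneous space of $H$.
\end{proof}

\subsection{Special linear groups}

\begin{lemma}\label{lem:2n}
Let $B$ be a commutative $k$-algebra with $2\leq\dim_k(B)<\infty$. If $\SL_{n+1}(B)$ acts algebraically, transitively and with finite kernel on a variety $Y$, then $\dim(Y)\geq 2n$.
\end{lemma}

\begin{proof}
If $B$ is not local, then $\SL_{n+1}(B)$ contains a torus of dimension $2n$. This torus acts with finite kernel, so its general orbits have dimension $2n$.

If $B$ is local, it has a one dimensional ideal $I$ with $I^2=0$. The corresponding congruence subgroup $U$ is a normal vector subgroup of $\SL_{n+1}(B)$, on which $\SL_{n+1}(k)$ acts by the adjoint representation. The stabilizers $U_y$, for $y\in Y$, are linear subspaces of $U$ of the same codimension $e\geq1$. Consider the vector bundle
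\[
E=\{(y,\lambda)\in Y\times U^*\mid \lambda|_{U_y}=0\},
\]
whose total space has dimension $\dim(Y)+e$. The subspace $U_y$ is constant along the orbit $Uy$, which has dimension $e$. So the image of $E$ in $U^*$ has dimension at most $\dim(Y)$. This image is invariant under $\SL_{n+1}(k)$ and contains a non-zero vector. All non-zero coadjoint orbits of $\SL_{n+1}$ have dimension at least $2n$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Theorem~\ref{thm:BT}, the geometric generic fibre $\bar X$ is equivariantly birational to a homogeneous space of $\SL_{n+1}(B)$, where $B$ is a finite dimensional commutative $\bar K_0$-algebra. The ideals of $\mathfrak{sl}_{n+1}\otimes B$ have the form $\mathfrak{sl}_{n+1}\otimes I$ for an ideal $I$ of $B$. After replacing $B$ by a quotient, we may therefore assume that the kernel of the action is finite. We have $B\neq0$ because $\rho$ is non-trivial, so $B=\bar K_0$ by Lemma~\ref{lem:2n}. Hence there are a field embedding $\iota\colon F\to\bar K_0$ and a rational action $\alpha$ of $\SL_{n+1,\bar K_0}$ on $\bar X$ such that $\rho(g)=\alpha(\iota(g))$ for all $g$.

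The dense subgroup $\SL_{n+1}(\Q)$ acts by transformations defined over $K_0$. So $\alpha$ is invariant under the Galois group of $\bar K_0/K_0$, and it is defined over $K_0$. In other words, $\alpha$ comes from a rational action of $\SL_{n+1,k}$ on $X$ that fixes the functions in $K_0$. All the $\rho(g)$ are defined over $K_0$, and $\alpha$ is injective on a root subgroup. It follows that $\iota(F)$ is fixed by the Galois group, so $\iota(F)\subset K_0$.

The field $F$ is generated by non-zero elements $a$ that have roots of all orders in $F$. For such an element, the divisor of $\iota(a)$ on a normal projective model of $X$ is divisible by every positive integer. So this divisor vanishes and $\iota(a)$ is constant. This shows that $\iota(F)\subset k$.
\end{proof}

\section{Further remarks and open questions}

\subsection{Optimality}
In the following examples $k=\C$, and $\C[\varepsilon]$ is the algebra of dual numbers.

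\begin{example}\label{ex:sharp}
Let $F=\R$ or $F=\C$. Two different embeddings of $F$ in $\C$ give an action of $\SL_{n+1}(F)$ on $\p^n\times\p^n$. A non-zero derivation $\delta\colon F\to\C$ gives a ring homomorphism $a\mapsto a+\delta(a)\varepsilon$ to $\C[\varepsilon]$, and hence an action on the tangent bundle of $\p^n$. In both cases the variety has dimension $2n$, and the Zariski closure of the image has dimension $2\dim(\SL_{n+1})$. So the bound in Theorem~\ref{thm:small} is optimal.
\end{example}

\begin{example}\label{ex:unbounded}
Choose algebraically independent numbers $a_1,a_2,\ldots\in\C$ and a derivation $\delta\colon\C\to\C[t]$ with $\delta(a_j)=t^j$. The previous construction, with $t$ as a parameter, gives an action of $\SL_2(\C)$ on the product of the tangent bundle of $\p^1$ with the affine line. Its image contains the transformations $(x,y,t)\mapsto(x+a_j,y+t^j,t)$, whose degrees are unbounded. So the assumption on invariant functions is needed to place $\rho(G)$ in an algebraic group over $k$.
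\end{example}

\begin{example}
The transformations $(x,y)\mapsto(x+c,y+P(x))$, with $c\in\C$ and $P\in\C[x]$, form a group of unbounded degree without non-constant invariant functions. It is a product of two abelian subgroups. Hence the second condition in Definition~\ref{def:adm} is needed for Theorem~\ref{thm:bounded}.
\end{example}

\subsection{Other fields}
The tangent space of a countable subgroup of $\Bir(X)$ is zero, so our arguments say nothing about the following question.

\begin{question}\label{ques:countable}
Does Theorem~\ref{thm:main} hold for Chevalley groups over countable fields of characteristic $0$, for instance for $\SL_n(\Q)$?
\end{question}

The analogous statement for $\SL_n(\mathbb{Z})$ is false, as the monomial action on the torus of dimension $n$ shows. Actions of such arithmetic groups in small dimension have been studied by Serge Cantat and Junyi Xie \cite{CX}.

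We used that $k$ has characteristic $0$ in Lemma~\ref{lem:char}(4) and whenever we applied generic smoothness.

\begin{question}
Does Theorem~\ref{thm:bounded} hold over algebraically closed fields of positive characteristic?
\end{question}

\begin{thebibliography}{CRX23}

\bibitem[BF13]{BF}
J.~Blanc and J.-P.~Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. (2) \textbf{178} (2013), 1173--1198.

\bibitem[BT73]{BT}
A.~Borel and J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. (2) \textbf{97} (1973), 499--571.

\bibitem[Can14]{Can}
S.~Cantat, \emph{Morphisms between Cremona groups, and characterization of rational varieties}, Compos. Math. \textbf{150} (2014), 1107--1124.

\bibitem[CRX23]{CRX}
S.~Cantat, A.~Regeta, and J.~Xie, \emph{Families of commuting automorphisms, and a characterization of the affine space}, Amer. J. Math. \textbf{145} (2023), 413--434.

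\bibitem[CX18]{CX}
S.~Cantat and J.~Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. \textbf{220} (2018), 239--295.

\bibitem[D\'es06]{Des}
J.~D\'eserti, \emph{Sur les automorphismes du groupe de Cremona}, Compos. Math. \textbf{142} (2006), 1459--1478.

\bibitem[HZ96]{HZ}
A.~Huckleberry and D.~Zaitsev, \emph{Actions of groups of birationally extendible automorphisms}, Geometric complex analysis (Hayama, 1995), World Scientific, 1996, 261--285.

\bibitem[Rap11]{Rap}
I.~A.~Rapinchuk, \emph{Linear representations of Chevalley groups over commutative rings}, Proc. Lond. Math. Soc. (3) \textbf{102} (2011), 951--983.

\bibitem[Ros56]{Ros}
M.~Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem[Spe69]{Spe}
D.~C.~Spencer, \emph{Overdetermined systems of linear partial differential equations}, Bull. Amer. Math. Soc. \textbf{75} (1969), 179--239.

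\bibitem[Ste16]{Ste}
R.~Steinberg, \emph{Lectures on Chevalley groups}, University Lecture Series, vol.~66, American Mathematical Society, 2016.

\bibitem[Tit74]{Tits}
J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes de Lie}, Symposia Mathematica, vol.~XIII, Academic Press, 1974, 479--499.

\bibitem[Ure18]{Ure}
C.~Urech, \emph{On homomorphisms between Cremona groups}, Ann. Inst. Fourier (Grenoble) \textbf{68} (2018), 53--100.

\bibitem[Wei55]{Weil}
A.~Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. \textbf{77} (1955), 355--391.

\end{thebibliography}

\end{document}
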